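\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,booktabs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sw}{\mathrm{SW}}
\newcommand{\cost}{\mathrm{SC}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\lp}{\mathrm{LP}}
\newcommand{\reg}{\mathsf{Reg}}
\newcommand{\poa}{\mathsf{PoA}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\PPAD}{\mathsf{PPAD}}
\newcommand{\va}{\bm{a}}
\newcommand{\vb}{\bm{b}}
\newcommand{\vp}{\bm{p}}
\newcommand{\vw}{\bm{w}}
\newcommand{\vx}{\bm{x}}
\newcommand{\vz}{\bm{z}}
\newcommand{\vnu}{\bm{\nu}}
\newcommand{\vsig}{\bm{\sigma}}

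\title{On the Welfare of Tractable Equilibria:\\ Sharp Thresholds Beyond Smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Roughgarden's \emph{smoothness} framework bounds the welfare of every outcome of no-regret learning. Anagnostides and Sandholm asked whether well-chosen efficient algorithms can do better while still reaching a coarse correlated equilibrium (CCE), and whether they can always match the worst Nash equilibrium. We address both questions. First, for \emph{every} class of games assembled from a family of constant-size local games, we show that a single local inequality determines the best welfare guarantee of an efficiently computable approximate CCE. When the inequality holds, the guarantee is attained within logarithmically many iterations. When it fails, attaining the guarantee is $\NP$-hard. Second, we compute the threshold in the canonical smooth games. In weighted congestion games with polynomial latencies of any degree, \emph{the smoothness bound is optimal} among polynomial-time algorithms. In unweighted affine congestion games it is not: the threshold is exactly $(7+2\sqrt7)/6\approx 2.049$ instead of $5/2$, and uncoupled gradient dynamics attain it. Finally, matching the worst Nash equilibrium of a given game is $\PPAD$-hard. This holds even if all Nash equilibria are nearly optimal and only a small fraction of their welfare is required.
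\end{abstract}

\section{Introduction}

The \emph{price of anarchy (PoA)} measures the welfare of the worst Nash equilibrium of a game~\cite{KP99}. Because Nash equilibria are hard to compute~\cite{DGP09,Rub18}, a bound on the PoA does not by itself say anything about outcomes that can be reached efficiently. The \emph{smoothness} framework~\cite{Rou15} is the standard remedy. A smoothness bound applies to all coarse correlated equilibria (CCE), and these are reached by any no-regret learning algorithm.

A smoothness bound therefore describes the \emph{worst} way of learning. Anagnostides and Sandholm~\cite{AS23} asked about the \emph{best} efficient way. They showed that clairvoyant gradient descent converges to the set of CCE and, under a genericity condition, exceeds the smoothness bound by a small game-dependent amount. Two questions remained. By how much can the smoothness bound be improved? And can one always compute a CCE whose welfare is at least a PoA fraction of the optimum? They singled out the latter as central. Optimizing exactly over CCE is $\NP$-hard in succinct games~\cite{PR08,BL15}, but this answers neither question. In this paper we determine the improvement exactly for a broad family of classes, and we answer the second question in the negative.

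\subsection{Our results}

Many games are sums of small \emph{local games}. In a congestion game, for example, each resource is a local game, and a strategy specifies what a player does on every resource. Smoothness is useful because it can be checked one local game at a time. Our main result is that the best efficiently computable CCE is also governed by a local inequality, which we call \emph{$\gamma$-roundability} (Definition~\ref{def:round}).

\begin{theorem}[Informal; see Theorem~\ref{thm:main}]
Let $\Gamma$ be any family of constant-size local games, and let $\gamma>0$. If $\Gamma$ is $\gamma$-roundable, then in every game assembled from $\Gamma$ one can compute in polynomial time an approximate CCE with welfare at least $\gamma\cdot\opt$, up to an arbitrarily small constant error. Otherwise, doing so is $\NP$-hard.
\end{theorem}

One algorithm is optimal for all classes. It outputs a no-regret sequence of logarithmically many mixed profiles, so more iterations do not improve the worst-case guarantee. The result is an equilibrium analogue of Raghavendra's theorem for constraint satisfaction~\cite{Rag08}. Since players may have arbitrary lists of strategies, the relevant relaxation is linear, and the hardness needs only $\mathsf{P}\neq\NP$.

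We then compute the threshold for congestion games, with no bound on the number of players per resource. Here players minimize costs, so smaller ratios are better. Let $\phi_d$ be the positive root of $(u+1)^d=u^{d+1}$.

\begin{theorem}[Informal; see Theorems~\ref{thm:weighted} and~\ref{thm:affine}]
Unless $\mathsf{P}=\NP$, the best ratio to the optimal social cost that an efficiently computable approximate CCE can guarantee is
\begin{enumerate}
\item exactly the smoothness bound $\phi_d^{d+1}$ in weighted congestion games with polynomial latencies of degree $d$, for every $d\ge1$;
\item exactly $(7+2\sqrt7)/6$ in unweighted congestion games with affine latencies.
\end{enumerate}
\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{lccc}
\toprule
Congestion games & Any efficiently & Efficiently computable & Smoothness\\
 & computable outcome & CCE (this paper) & bound\\
\midrule
unweighted, affine & $2$ & $2.048\ldots$ & $2.5$\\
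weighted, affine & $2$ & $2.618\ldots$ & $2.618\ldots$\\
weighted, cubic & $15$ & $47.8\ldots$ & $47.8\ldots$\\
weighted, degree $d$ & $\mathrm{Bell}_{d+1}$ & $\phi_d^{d+1}$ & $\phi_d^{d+1}$\\
\bottomrule
\end{tabular}
\caption{Optimal ratios. The first column is due to~\cite{MS18,PG24}, and the last to~\cite{AAE05,CK05a,ADGMS11,Rou15}.}
\label{tab:ratios}
\end{table}

Both possible behaviors thus occur in the same textbook model (Table~\ref{tab:ratios}). With weights, \emph{every} no-regret algorithm is already optimal in the worst case. Without weights, a simple change to gradient descent closes about nine tenths of the gap between the smoothness bound and the best approximation algorithm, and it converges to approximate Nash equilibria. The remaining tenth cannot be closed. Both lower bounds hold even against the benchmark of the best pure Nash equilibrium, so the obstacle is finding a good equilibrium and not its existence.

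These thresholds are worst-case guarantees for a class. The second question of~\cite{AS23} concerns the PoA of an individual game.

\begin{theorem}[Informal; see Theorem~\ref{thm:ppad}]
For every $\epsilon>0$, it is $\PPAD$-hard to compute a CCE with welfare at least $\epsilon\cdot\opt$ in polymatrix games with $\poa\ge1-\epsilon$.
\end{theorem}

A Nash equilibrium is itself a CCE. Hence attaining the PoA is exactly as hard as computing a Nash equilibrium.

\paragraph{Roadmap} Section~\ref{sec:prel} fixes the model. Section~\ref{sec:main} presents the general threshold, Section~\ref{sec:congestion} treats congestion games, and Section~\ref{sec:ppad} treats the PoA of individual games. Related work and open problems follow in Sections~\ref{sec:related} and~\ref{sec:conclusion}. Complete proofs are in Appendix~\ref{app:proofs}.

\section{Background}
\label{sec:prel}

\paragraph{Games and equilibria} Player $i\in[n]$ has a finite action set $\cA_i$ and a utility $u_i$, which we extend to distributions by taking expectations. The \emph{social welfare} is $\sw=\sum_i u_i$, and $\opt$ is its maximum. For a distribution $\vsig$ over action profiles, let
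\[
\reg_i(\vsig)=\max\Big\{0,\ \max_{a_i'\in\cA_i}\E_{\va\sim\vsig}\big[u_i(a_i',\va_{-i})-u_i(\va)\big]\Big\}.
\]
We call $\vsig$ an \emph{$\epsilon$-CCE} if $\reg_i(\vsig)\le\epsilon$ for all $i$, and an \emph{$\epsilon$-Nash equilibrium} if it is also a product distribution. The \emph{total regret} of $\vsig$ is $\sum_i\reg_i(\vsig)$. Algorithms output $\vsig$ as a mixture of polynomially many product distributions. If $\vsig$ is the uniform mixture of the iterates of some dynamics, then $\reg_i(\vsig)$ is the positive part of the average regret of player $i$.

\paragraph{Price of anarchy and smoothness} For nonnegative utilities, $\poa$ is the smallest welfare of a Nash equilibrium divided by $\opt$. A game is \emph{$(\lambda,\mu)$-smooth}~\cite{Rou15} if an optimal profile $\va^\star$ satisfies $\sum_iu_i(a_i^\star,\va_{-i})\ge\lambda\opt-\mu\,\sw(\va)$ for all $\va$. Every CCE then has welfare at least $\frac{\lambda}{1+\mu}\opt$.

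\paragraph{Local games} Fix an integer $k$ and a finite set $B$. A \emph{local game} $g$ has $k$ \emph{slots}, each with action set $B$, and rational utilities $u_j^g:B^k\to[-1,1]$. We write $\sw^g=\sum_ju_j^g$. Let $\Gamma$ be any family of local games. A game \emph{assembled from $\Gamma$} has explicitly listed action sets and a list of \emph{components}. Each component $e$ consists of
\begin{itemize}
\item a weight $\omega_e>0$, with $\sum_e\omega_e=1$, and a local game $g_e\in\Gamma$;
\item $k$ distinct players occupying its slots;
\item for each of these players, a map from her actions to $B$.
\end{itemize}
A player's utility is the weighted sum of her utilities in the components she occupies. Her \emph{stake} $\omega(i)$ is the total weight of these components. We assume $\omega(i)>0$, and note that $\sum_i\omega(i)=k$. Examples include polymatrix games whose edges are played through bounded-size projections of the actions, as well as congestion and covering games in which each resource is available to at most $k$ players.

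\paragraph{Congestion games} In a \emph{weighted congestion game}, player $i$ has a positive weight and a list of subsets of a set of resources. The \emph{load} of a resource is the total weight of its users. Its \emph{latency} is a polynomial in the load with nonnegative coefficients. The cost $c_i$ of player $i$ is her weight times the total latency of her resources, and the \emph{social cost} is $\cost=\sum_ic_i$. The game is \emph{unweighted} if all weights are $1$. We regard costs as negated utilities, and in this context $\opt$ denotes the minimum social cost.

\section{A threshold for every class of local games}
\label{sec:main}

Given multipliers $\vz\ge0$ and mixed deviations $\vw=(\vw_i)_i$, the \emph{Lagrangian} of a game is
\begin{equation}
\label{eq:lagr}
\cL_{\vz,\vw}(\vp)=\sw(\vp)+\sum_iz_i\big(u_i(\vp)-u_i(\vw_i,\vp_{-i})\big).
\end{equation}
Every distribution $\vsig$ satisfies
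\begin{equation}
\label{eq:weak}
\sw(\vsig)\le\max_{\va}\cL_{\vz,\vw}(\va)+\sum_iz_i\reg_i(\vsig).
\end{equation}
By linear programming duality, a good CCE exists exactly when every Lagrangian has a good maximizer. The next definition asks that a good maximizer be obtainable by a very restricted rule. Each player independently plays either her share of a good outcome or her deviation, with a probability that depends only on her multiplier.

\begin{definition}[Roundability]
\label{def:round}
A family $\Gamma$ is \emph{$\gamma$-roundable} if for every finite set $Z\subset\R_{\ge0}$ there is a random function $t:Z\to[0,1]$ with the following property. For all $g\in\Gamma$, $\vnu\in\Delta(B^k)$, $\vw\in\Delta(B)^k$ and $\vz\in Z^k$,
\begin{equation}
\label{eq:round}
\E_t\big[\cL^g_{\vz,\vw}(\vp)\big]\ge\gamma\cdot\sw^g(\vnu),\qquad\text{where }\ \vp_j=t(z_j)\,\vnu_j+(1-t(z_j))\,\vw_j.
\end{equation}
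Here $\cL^g$ is the Lagrangian of $g$, $\vnu_j$ is the $j$th marginal of $\vnu$, and $\vp$ is the product of the $\vp_j$.
\end{definition}

Like smoothness, \eqref{eq:round} involves one local game at a time. For $Z=\{0\}$ it says that replacing $\vnu$ by the product of its marginals retains a $\gamma$ fraction of the welfare, which is a bound on the \emph{correlation gap}~\cite{ADSY10}. The positive multipliers account for incentives.

\begin{theorem}
\label{thm:main}
Fix a family $\Gamma$ of local games and a rational $\gamma>0$.
\begin{enumerate}
\item\label{item:alg} Suppose that $\Gamma$ is $\gamma$-roundable. For every constant $\epsilon>0$ there is a polynomial-time algorithm that, given a game assembled from $\Gamma$, outputs $T=O(\epsilon^{-2}\log\sum_i|\cA_i|)$ mixed profiles whose uniform mixture $\vsig$ satisfies
\[
\reg_i(\vsig)\le\epsilon\,\omega(i)\ \text{ for all }i,\qquad\sw(\vsig)\ge\gamma\cdot\opt-\epsilon.
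\]
\item\label{item:hard} Suppose that $\Gamma$ is not $\gamma$-roundable. Then there are constants $c$ and $\epsilon>0$ for which it is $\NP$-hard to distinguish the following two kinds of games assembled from $\Gamma$: those with $\opt\ge c$, and those in which every distribution of total regret at most $\epsilon$ has welfare less than $\gamma c-\epsilon$.
\end{enumerate}
\end{theorem}

In the second case, the guarantee of the first (with accuracy $\epsilon/k$) would imply $\mathsf{P}=\NP$. The theorem makes no assumption on the sign of the utilities, so it covers cost minimization as well.

\paragraph{Proof sketch of Theorem~\ref{thm:main}} The algorithm solves a linear relaxation of welfare maximization once. It then runs multiplicative weights over the welfare constraint and the CCE constraints. In each iteration it must find a profile with a large Lagrangian, and~\eqref{eq:round} shows that one of the profiles indexed by $t$ will do. The obstacle is that the multipliers take many values and are unbounded. We show that there is a bounded scale above which players can be frozen at their deviations at negligible cost. The remaining multipliers can be rounded to constantly many values, and $t$ is found by enumeration.

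For the converse, a violation of~\eqref{eq:round} yields a finite mixture of local games on which every $t$ fails. The next lemma turns any such mixture into a hardness result. We also use it for congestion games, so we allow the local games to have different numbers of slots and arbitrary rational utilities.

\begin{definition}[Blueprint]
A \emph{blueprint} has a finite set $\Theta$ of \emph{types}, multipliers $z_\theta\ge0$, and finitely many \emph{configurations}. A configuration $q$ consists of a weight $\omega_q>0$, a local game $g$, a type $\theta_j$ for each slot $j$, a joint distribution $\vnu$, and deviations $\vw$. All weights and probabilities are rational. For $t\in[0,1]^\Theta$, let $\vp_j=t(\theta_j)\vnu_j+(1-t(\theta_j))\vw_j$ and $z_j=z_{\theta_j}$, and set
\[
c=\sum_q\omega_q\,\sw^g(\vnu),\qquad s=\max_{t\in[0,1]^\Theta}\ \sum_q\omega_q\,\cL^g_{\vz,\vw}(\vp).
\]
The blueprint is \emph{stable} if, for each type $\theta$ and for both choices $\vx_j\equiv\vw_j$ and $\vx_j\equiv\vnu_j$,
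\[
\sum_q\omega_q\sum_{j:\theta_j=\theta}\big(u_j^g(\vx_j\times\vnu_{-j})-u_j^g(\vnu)\big)\le0.
\]
\end{definition}

\begin{lemma}
\label{lem:blueprint}
For every blueprint and every $\delta>0$, it is $\NP$-hard to distinguish the following two cases. The input is a game assembled from the local games of the blueprint, of total weight $\sum_q\omega_q$, in which each player has a type and occupies only slots of that type.
\begin{itemize}
\item \textsc{Yes}: some action profile has welfare $c$. If the blueprint is stable, this profile is a pure Nash equilibrium.
\item \textsc{No}: every distribution $\vsig$ has $\sw(\vsig)\le s+\delta+(\max_\theta z_\theta)\sum_i\reg_i(\vsig)$.
\end{itemize}
\end{lemma}

The reduction is from label cover, in the style of Feige~\cite{Fei98}. Each player either plays a default action, which realizes $\vw$, or names a label. Consistent labels realize the correlated distribution $\vnu$, whereas inconsistent ones realize only independent samples of its marginals. In a \textsc{No} instance, the only remaining freedom is the fraction $t(\theta)$ of players of each type who name a label.

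\section{Congestion games}
\label{sec:congestion}

We now evaluate the threshold. Both results of this section are multiplicative and allow any number of players per resource.

\subsection{Weighted games: smoothness is optimal}

In weighted congestion games of degree $d$, a smoothness argument shows that every CCE has social cost at most $\phi_d^{d+1}\opt$~\cite{ADGMS11,BGR14}. No efficient algorithm can guarantee less.

\begin{theorem}
\label{thm:weighted}
For every integer $d\ge1$ and every $\epsilon>0$ there is $\delta>0$ such that the following is $\NP$-hard. Given $c>0$ and a weighted congestion game whose latencies are multiples of $u^d$, distinguish between:
\begin{itemize}
\item some pure Nash equilibrium has social cost $c$;
\item every distribution of total regret at most $\delta c$ has social cost at least $(\phi_d^{d+1}-\epsilon)c$.
\end{itemize}
\end{theorem}

\paragraph{Proof sketch of Theorem~\ref{thm:weighted}} In the good equilibrium, each resource carries one heavy player and has load $1$. In the default profile, it carries many light players of total weight $r\approx\phi_d$. An algorithm that cannot solve label cover sees a Poisson number of heavy players. We show that these random collisions make the default action preferable, on aggregate, whatever fraction of the players abandons it. Each player has a single weight, so she must be heavy on some resources and light on others. We therefore use a long chain of weight classes, and control the total regret along the chain by a telescoping inequality (Lemma~\ref{lem:poisson}).

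\subsection{Unweighted affine games: smoothness can be beaten}

Let resource $e$ have latency $\alpha_eN+\beta_e$ under load $N$. For a mixed profile $\vx$, let $N_e$ be the random load and $y_e=\E N_e$. Consider Rosenthal's potential~\cite{Ros73} and a convex upper bound on it:
\[
\Phi(\vx)=\sum_e\E\Big[\alpha_e\frac{N_e^2+N_e}{2}+\beta_eN_e\Big],\qquad\hat\Phi(\vx)=\sum_e\Big[\alpha_e\Big(\frac{y_e^2}{2}+y_e\Big)+\beta_ey_e\Big].
\]
We have $\Phi\le\hat\Phi$ because $\E N_e^2\le y_e^2+y_e$. The dynamics have two phases. For the first $\lceil\sqrt T\rceil$ iterations, each player runs projected gradient descent on the latencies $\alpha_e(y_e+1)+\beta_e$. That is, she treats her own mixed strategy as one more opponent. For the remaining iterations she runs projected gradient descent on her true cost. The step size is $1/L$, where $L$ is a Lipschitz constant of both $\nabla\Phi$ and $\nabla\hat\Phi$.

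\begin{theorem}
\label{thm:affine}
Let $\alpha^\star=(7+2\sqrt7)/6$, and consider unweighted affine congestion games.
\begin{enumerate}
\item\label{item:dyn} The iterates of the two-phase dynamics satisfy
\[
\frac1T\sum_{t=1}^T\sum_i\reg_i(\vx^{(t)})=O\Big(\frac1{\sqrt T}\Big),\qquad\frac1T\sum_{t=1}^T\cost(\vx^{(t)})\le\alpha^\star\opt+O\Big(\frac1{\sqrt T}\Big).
\]
The hidden constants are polynomial in the size of the game and its largest coefficient. In particular, every player has regret $O(\sqrt T)$.
\item\label{item:pure} A pure profile with total regret at most $\epsilon\,\opt$ and social cost at most $(\alpha^\star+\epsilon)\opt$ can be computed in time polynomial in the input size and $1/\epsilon$.
\item\label{item:affhard} The conclusion of Theorem~\ref{thm:weighted} holds for unweighted games with linear latencies, with $\alpha^\star$ in place of $\phi_d^{d+1}$.
\end{enumerate}
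\end{theorem}

In the hard instances of both theorems $\opt=O(c)$. The lower bounds therefore also apply when the total regret is measured relative to $\opt$, as in Item~\ref{item:pure}.

\paragraph{Proof sketch of Theorem~\ref{thm:affine}} The first phase minimizes $\hat\Phi$, and the second never increases $\Phi$. The dynamics thus reach approximate equilibria with $\Phi\le\min\hat\Phi+o(1)$. A suitable combination of this bound with the equilibrium conditions gives $\alpha^\star$ (Lemma~\ref{lem:affine}). That combination is tight for three kinds of resources, and they form the blueprint for the lower bound.

\section{Attaining the price of anarchy is intractable}
\label{sec:ppad}

We turn to the second question of~\cite{AS23}. The task is to output a CCE that is at least as good as the worst Nash equilibrium of the given game. In polymatrix games this reduces to computing an exact Nash equilibrium, which is in $\PPAD$~\cite{EY10}. It cannot be done more cheaply.

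\begin{theorem}
\label{thm:ppad}
For every constant $\epsilon\in(0,1)$ the following is $\PPAD$-hard, for some $\eta=1/\mathrm{poly}(n)$. The input is an $n$-player polymatrix game of bounded degree, with nonnegative utilities and constantly many actions per player, in which every $\eta$-Nash equilibrium has welfare at least $(1-\epsilon)\opt$. The output is an $\eta$-CCE with welfare at least $\epsilon\cdot\opt$.
\end{theorem}

Welfare maximization is easy in our instances: almost all of the welfare is obtained as soon as one particular player avoids one particular action. The difficulty lies entirely in the incentive constraints.

\paragraph{Proof sketch of Theorem~\ref{thm:ppad}} \emph{Proposers} encode a mixed profile of a hard game in their pure actions. A chain of \emph{checkers} may certify that this profile is an approximate Nash equilibrium, and welfare is generated only if the last checker does so. In a Nash equilibrium the proposers are predictable and correct, so all checkers certify. In a CCE the proposers need not be correct. However, a checker can always abstain, and false certificates are heavily fined. Hence any CCE with noticeable welfare has a correct proposal in its support.

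\section{Further related work}
\label{sec:related}

\paragraph{Computing good equilibria} Optimal correlated equilibria are $\NP$-hard to compute in most succinct games~\cite{PR08}, as is any CCE better than the worst one~\cite{BL15}. Optimal sparse CCE are hard even with two players~\cite{AKS24}. The Lagrangian~\eqref{eq:lagr} is the deviation-adjusted welfare of Jiang and Leyton-Brown~\cite{JL11}, and the observation that playing $\vw$ makes its incentive terms vanish underlies~\cite{HS89,PR08}. Improvements over the smoothness bound by a game-dependent amount appear in~\cite{APFS22,AS23,AFSZ26}. Closest in spirit to Theorem~\ref{thm:weighted} is the tight inapproximability of welfare-maximizing autobidding equilibria~\cite{AGPS26}, which concerns a different model and solution concept. Roughgarden~\cite{Rou14} derives lower bounds on the PoA from hardness of approximation. Theorem~\ref{thm:ppad} shows that a good PoA does not, conversely, yield an efficient algorithm.

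\paragraph{Congestion games} Makarychev and Sviridenko~\cite{MS18} analyze independent rounding by comparison with Poisson variables. Paccagnan and Gairing~\cite{PG24} prove the matching hardness, and attain the optimal ratio at equilibrium by adding \emph{taxes}. We use the Poisson viewpoint of these papers, and Table~\ref{tab:ratios} shows what is lost without taxes. Combining a potential bound with the equilibrium conditions, and building matching instances in which a bad strategy dominates, comes from work on the \emph{price of stability}~\cite{CK05b,CFKKM11,CG16}. That quantity ignores computation. It equals $1+1/\sqrt3$ in unweighted affine games, and it is at least $(\phi_d/2)^{d+1}$ asymptotically in weighted games~\cite{CGGS19}. Good equilibria can be computed efficiently when the strategy sets have polyhedral structure~\cite{KS21}. Leading dynamics to good equilibria from a warm start was studied in~\cite{BBM13}.

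\section{Conclusions and future work}
\label{sec:conclusion}

For games assembled from local games, the best efficiently computable CCE is characterized by a local inequality. The resulting threshold coincides with the smoothness bound in weighted polynomial congestion games, and is strictly better in unweighted affine ones. The PoA of an individual game is in general out of reach.

Several questions remain. The general algorithm is centralized, and its running time depends very poorly on $\epsilon$. Can the threshold always be attained by uncoupled dynamics at inverse-polynomial accuracy, as it is in Theorem~\ref{thm:affine}? Our lower bounds use general strategy sets, so we do not know the thresholds for network congestion games. The threshold for unweighted games of degree $d\ge2$ is also open, as is an analogue of Theorem~\ref{thm:main} for correlated equilibria.

\appendix

\section{Omitted proofs}
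\label{app:proofs}

\subsection{Proof of Theorem~\ref{thm:main}, Item~\ref{item:alg}}

We start from the following linear program. It has a distribution $\vx_i\in\Delta(\cA_i)$ for each player and a distribution $\vnu^e\in\Delta(B^k)$ for each component. The $j$th marginal of $\vnu^e$ must equal the image in $B$ of the distribution $\vx_i$ of the player $i$ in slot $j$. The objective is to maximize $\sum_e\omega_e\sw^{g_e}(\vnu^e)$. Fix an optimal solution, and let $\lp\ge\opt$ be its value.

\begin{lemma}
\label{lem:oracle}
Let $\Gamma$ be $\gamma$-roundable, and let $H,\epsilon>0$ be constants. Given $\vw$ and $\vz\ge0$ with $\sum_i\omega(i)z_i\le H$, one can find in polynomial time a product distribution $\vp$ with $\cL_{\vz,\vw}(\vp)\ge\gamma\,\lp-\epsilon$.
\end{lemma}

\begin{proof}
Let $D(K)=\sum_{i:z_i>K}\omega(i)$. Since $\sum_{j\ge0:\,2^j<z}2^j\le2z$, we have $\sum_{j\ge0}2^jD(2^j)\le2H$. Put $J=\lceil8Hk(3+\gamma)/\epsilon\rceil$. Some $K\in\{1,2,4,\dots,2^{J-1}\}$ then satisfies $K\,D(K)\le2H/J$. Call player $i$ \emph{frozen} if $z_i>K$.

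Round the multipliers of the other players down to multiples of $\epsilon/(8k)$, and call the result $\vz'$. This changes the Lagrangian by at most $\frac{\epsilon}{8k}\sum_i2\omega(i)=\epsilon/4$ at every point. The rounded values lie in a set $Z$ of constant size. For $t\in[0,1]^Z$, define $\vp^t$ by
\[
\vp_i^t=\vw_i\ \text{ if $i$ is frozen},\qquad\vp^t_i=t(z_i')\vx_i+(1-t(z_i'))\vw_i\ \text{ otherwise}.
\]
The Lagrangian $\cL_{\vz',\vw}(\vp^t)$ is the weighted sum of the local Lagrangians of the components. Draw $t$ as in Definition~\ref{def:round}.
\begin{itemize}
\item If $e$ has no frozen player, its local Lagrangian has expectation at least $\gamma\,\sw^{g_e}(\vnu^e)$ by~\eqref{eq:round}.
\item The other components have total weight at most $D(K)$. In each of them the terms of the frozen players vanish. Its local Lagrangian is therefore at least $-k-2kK\ge\gamma\,\sw^{g_e}(\vnu^e)-k(3+\gamma)K$.
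\end{itemize}
The second kind loses at most $k(3+\gamma)KD(K)\le\epsilon/4$ in total. Hence some $t$ has $\cL_{\vz,\vw}(\vp^t)\ge\gamma\,\lp-\epsilon/2$.

Each local Lagrangian is bounded by $k(1+2K)$ and is affine in each of its $k$ mixing probabilities. So $t\mapsto\cL_{\vz,\vw}(\vp^t)$ is $2k^2(1+2K)$-Lipschitz in the $\ell_\infty$ norm. Searching a grid of constant size finds a $t$ within $\epsilon/2$ of the maximum.
\end{proof}

To prove the theorem, consider the constraint functions
\[
f_0(\vp)=\gamma\,\lp-\sw(\vp),\qquad f_{i,a}(\vp)=\frac{u_i(a,\vp_{-i})-u_i(\vp)}{\omega(i)}\quad(i\in[n],\ a\in\cA_i).
\]
They are bounded in absolute value by $G=\max\{2,(1+\gamma)k\}$. We claim that, for any probability vector $\bm y$ over the constraints, we can find a product distribution $\vp$ with
\[
y_0f_0(\vp)+\sum_{i,a}y_{i,a}f_{i,a}(\vp)\le\epsilon/2.
\]
Let $y_i=\sum_ay_{i,a}$, and let $\vw_i$ be proportional to $(y_{i,a})_a$ (arbitrary if $y_i=0$).

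If $y_0\le\epsilon/(2G)$, take $\vp=\vw$, which makes the sum over $(i,a)$ zero. Otherwise put $z_i=y_i/(y_0\,\omega(i))$. Then $\sum_i\omega(i)z_i\le2G/\epsilon$, and the left-hand side equals $y_0(\gamma\,\lp-\cL_{\vz,\vw}(\vp))$. Lemma~\ref{lem:oracle} with accuracy $\epsilon/2$ proves the claim.

Now choose $\bm y$ by multiplicative weights~\cite{AHK12}, and answer each $\bm y$ as in the claim. After $T=O(G^2\epsilon^{-2}\log\sum_i|\cA_i|)$ iterations, the average of each constraint function exceeds the average of the weighted sums by at most $\epsilon/2$. All the averages are thus at most $\epsilon$. Since $\gamma\,\lp\ge\gamma\,\opt$, this is the assertion. \qed

\subsection{Proof of Lemma~\ref{lem:blueprint} and of Theorem~\ref{thm:main}, Item~\ref{item:hard}}

A \emph{label cover} instance is a bipartite graph on $X\cup Y$ with a map $\pi_{xy}:[\ell]\to[\ell']$ for each edge $(x,y)$. A labeling $l$ satisfies the edge if $\pi_{xy}(l(x))=l(y)$. We use the following result~\cite{ALMSS98,Raz98}. For every $\delta_0>0$ there are constants $\ell,\ell'$ such that it is $\NP$-hard to distinguish instances in which all edges can be satisfied from those in which at most a $\delta_0$ fraction can.

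\begin{proof}[Proof of Lemma~\ref{lem:blueprint}]
By scaling, assume $\sum_q\omega_q=1$. Let $k$ be the largest number of slots, and let $N=k+\lceil1/\delta_0\rceil$. The players are the triples $(x,\theta,m)\in X\times\Theta\times[N]$. Their actions are the labels in $[\ell]$ and a default action $0$. We set $\pi_{xy}(0)=0$. The components are the outcomes of the following experiment, weighted by their probabilities.
\begin{enumerate}
\item Draw a configuration $q$ with probability $\omega_q$. Independently, let $y$ be the endpoint in $Y$ of a uniformly random edge.
\item For each slot $j$, independently draw a uniformly random neighbor $x_j$ of $y$. Draw distinct indices $m_j\in[N]$ uniformly at random. Player $(x_j,\theta_j,m_j)$ occupies slot $j$.
\item Draw $\vb^{(0)}$ from the product of the $\vw_j$, and draw $\vb^{(1)},\dots,\vb^{(\ell')}$ from $\vnu$, all independently. Action $a$ of the player in slot $j$ is mapped to the $j$th coordinate of $\vb^{(\pi_{x_jy}(a))}$.
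\end{enumerate}
The game has polynomial size, because the blueprint, $N$ and $\ell'$ are constants.

\emph{Completeness.} Let $l$ satisfy all edges, and let each $(x,\theta,m)$ play $l(x)$. The local profile is then $\vb^{(l(y))}\sim\vnu$, so the welfare is $c$.

Fix a player $(x,\theta,m)$ and a neighbor $y$ of $x$. For each configuration $q$ and each slot $j$ of type $\theta$, the probability that $q$ and $y$ are drawn and she occupies $j$ is $\omega_q$ times a factor independent of $q$ and $j$. If she deviates, then on the components with this $y$ one of three things happens. Her local actions are unchanged, or they are all independent draws from $\vw_j$, or they are all independent draws from $\vnu_j$. Stability says that she gains in none of these cases. Summing over $y$ shows that the profile is a Nash equilibrium.

\emph{Soundness.} Give each player of type $\theta$ the multiplier $z_\theta$ and the deviation $0$. Fix an action profile $\va$. Its Lagrangian is the expectation, over the experiment, of the local Lagrangian of the realized local profile with deviations $\vb^{(0)}$. This local quantity is bounded in absolute value by a constant $U$ that depends only on the blueprint. We modify the experiment twice.

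First, draw the indices $m_j$ independently. This changes the distribution by at most $k^2\delta_0$ in total variation.

Second, give each slot its own independent copy of $\vb^{(1)},\dots,\vb^{(\ell')}$. This has no effect on the expectation unless the actions in two slots $j\ne j'$ have the same nonzero projection. For a given $q$ and a given pair of slots, that event has probability at most $\delta_0$. To see this, label each $x$ by the action of $(x,\theta_j,m)$ for a random $m$. Label each $y$ by the projection of the action of $(x',\theta_{j'},m')$ for a random neighbor $x'$ and a random $m'$. Use an arbitrary label whenever the action is $0$. The expected fraction of satisfied edges is at least the probability in question.

The two modifications change the expectation by at most $4Uk^2\delta_0$. Let $t_y(\theta)$ be the probability that $(x,\theta,m)$ plays a label, for a random neighbor $x$ of $y$ and a random $m$. In the modified experiment, the slots are independent given $q$ and $y$. Slot $j$ plays from $t_y(\theta_j)\vnu_j+(1-t_y(\theta_j))\vw_j$, and its deviation is a draw from $\vw_j$ that is independent of the other slots. The expectation given $y$ is therefore at most $s$.

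Taking $\delta_0=\delta/(4Uk^2)$, every profile has Lagrangian at most $s+\delta$. Now apply~\eqref{eq:weak}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, Item~\ref{item:hard}]
Let $Z$ be a set for which Definition~\ref{def:round} fails. For a tuple $q=(g,\vnu,\vw,\vz)$, let $f_q(t)=\cL^g_{\vz,\vw}(\vp)-\gamma\,\sw^g(\vnu)$, a continuous function on $[0,1]^Z$.

The probability measures $P$ on $[0,1]^Z$ form a weakly compact set. Its closed subsets $\{P:\E_Pf_q\ge0\}$ have empty intersection, so the same is true for some finite set $Q$ of tuples. The compact convex set $\{(\E_Pf_q)_{q\in Q}\}$ is thus disjoint from the nonnegative orthant. Separating them gives weights $\omega_q\ge0$ with sum $1$ and $\max_t\sum_q\omega_qf_q(t)<0$. The strict inequality survives a small perturbation that makes the weights and probabilities rational.

We obtain a blueprint with types $\Theta=Z$ and $s<\gamma c$. Apply Lemma~\ref{lem:blueprint} with $\delta=(\gamma c-s)/2$, and take $\epsilon>0$ with $\epsilon(1+\max Z)<\delta$.
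\end{proof}

\subsection{Proof of Theorem~\ref{thm:weighted}}
\label{app:weighted}

\paragraph{Resources as configurations} A resource is a local game in which each slot either uses it or does not. We need two kinds of slots. A \emph{planted} slot does not use the resource under $\vw$. A \emph{default} slot uses it under $\vw$ and does not use it under $\vnu$. Lemma~\ref{lem:blueprint} then produces a congestion game, with the component weights absorbed into the latencies. A resource of latency zero can be added to any empty strategy.

All types will have the same multiplier $z$. In terms of costs, the lemma compares the planted cost $\sum_q\omega_q\cost(\vnu)$ with the minimum over $t$ of
\begin{equation}
\label{eq:costlagr}
\sum_q\omega_q\Big[\cost(\vp)+z\sum_jt(\theta_j)\big(c_j(\vnu_j,\vp_{-j})-c_j(\vw_j,\vp_{-j})\big)\Big].
\end{equation}
If this minimum exceeds $\rho$ times the planted cost and the blueprint is stable, the lemma gives the gap $\rho$ in the form stated in the theorem.

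The following inequality is the heart of the proof. Write $\phi=\phi_d>1$, and fix a rational $r\in(1,\phi)$. For $s,t\in[0,1]$, let $L=r(1-s)+\mathrm{Poi}(t)$ and
\[
F(s,t)=t\,\E(L+1)^d-s\,r\,\E L^d.
\]

\begin{lemma}
\label{lem:poisson}
There are $\eta>0$ and a nondecreasing function $V:[0,1]\to\R$ with $V(0)=0$ such that $F(s,t)\ge V(t)-V(s)+\eta t^2$ for all $s,t\in[0,1]$.
\end{lemma}

\begin{proof}
Let $A=\E(L+1)^d$, $b=\E L^d$ and $\kappa=d/(\phi+1)$. A Poisson variable $P$ of mean $t$ satisfies $\E[Pf(P)]=t\,\E f(P+1)$. Hence
\begin{equation}
\label{eq:stein}
\E L^{d+1}=r(1-s)\,b+tA,\qquad\text{and so}\qquad F=\E L^{d+1}-rb.
\end{equation}
The function $(1+1/u)^d$ is convex for $u>0$. At $u=\phi$ it has value $\phi$ and slope $-\kappa$. Multiplying its tangent inequality by $u^d$ gives
\[
(u+1)^d\ge\phi u^d-\kappa(u^{d+1}-\phi u^d)\qquad\text{for all }u\ge0.
\]
Take expectations at $u=L$. By~\eqref{eq:stein} and $r<\phi$, we get $A\ge\phi b-\kappa F$. Substituting into $F=tA-srb$ and rearranging,
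\begin{equation}
\label{eq:Fbound}
F\ge\big(r(t-s)+(\phi-r)t\big)\,h(s,t),\qquad\text{where }\ h(s,t)=\frac{b}{1+\kappa t}.
\end{equation}

Clearly $h$ is nonincreasing in $s$. We claim that it is nondecreasing in $t$. For $t>0$ we have $\partial_tb=A-b=\xi b$ for some $\xi\ge0$. Using $(L+1)^d\ge L^d+dL^{d-1}$, the Cauchy--Schwarz inequality $\E L^{d-1}\,\E L^{d+1}\ge b^2$, and~\eqref{eq:stein},
\[
\xi\ge\frac{d\,b}{\E L^{d+1}}=\frac{d}{r(1-s)+t(1+\xi)}\ge\frac{\kappa}{1+t\xi}.
\]
It follows that $\xi(1+\kappa t)\ge\kappa$: this is trivial if $\xi\ge\kappa$, and otherwise $1+\kappa t\ge1+t\xi$. This inequality is equivalent to $\partial_th\ge0$, which proves the claim.

Define $V(t)=r\int_0^th(u,u)\,du$. By the two monotonicity properties, $h(s,t)\ge h(u,u)$ when $s\le u\le t$, and $h(s,t)\le h(u,u)$ when $t\le u\le s$. In both cases $r(t-s)h(s,t)\ge V(t)-V(s)$. Finally, $b\ge\E[\mathrm{Poi}(t)^d]\ge t$. So~\eqref{eq:Fbound} gives the lemma with $\eta=(\phi-r)/(1+\kappa)$.
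\end{proof}

\paragraph{The blueprint} Let $J$ and $M$ be large integers with $rM$ integral. The types are $0,1,\dots,J$, and players of type $j$ have weight $M^j$. All configurations have weight $1$.

For each $j\in[J]$, configuration $j$ is a resource with latency $M^{-j(d+1)}u^d$. It has $M$ planted slots of type $j$ and $rM$ default slots of type $j-1$. Under $\vnu$, exactly one planted slot, chosen uniformly at random, uses it. If the load is $M^jL$, then a planted user pays $L^d$ and a default user pays $L^d/M$. One further configuration has a single default slot of type $J$, which pays $2$ when it uses the resource.

The planted cost is $J$, and the blueprint is stable. Indeed, under $\vnu$ the slots of type $0$ pay nothing, and those of each type $j\ge1$ pay $1$ in total. Deviating to $\vw$ costs the slots of type $j\ge 1$ at least $\min\{r,2\}>1$ in total. Deviating to a fresh draw from its marginal, a planted slot uses the resource with the same probability as before, and at no smaller load.

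Write $t_j=t(j)$. In configuration $j$, the normalized load is
\[
\mathrm{Bin}(rM,1-t_{j-1})/M+\mathrm{Bin}(M,t_j/M),
\]
with independent summands. Its moments are polynomials in $(t_{j-1},t_j)$ of bounded degree. As $M\to\infty$, their coefficients converge to those of the moments of $L_j=r(1-t_{j-1})+\mathrm{Poi}(t_j)$. The same is true if one slot is removed. The term of configuration $j$ in~\eqref{eq:costlagr} therefore converges uniformly to $\E L_j^{d+1}+zF(t_{j-1},t_j)$. The last configuration contributes at least $-2z$.

Put $Q=(d+1)r^{d+1}$. Then $\E L_j^{d+1}\ge r^{d+1}(1-t_{j-1})^{d+1}\ge r^{d+1}-Qt_{j-1}$. By Lemma~\ref{lem:poisson}, the limit of~\eqref{eq:costlagr} is at least
\begin{align*}
&Jr^{d+1}-Q+\sum_{j=1}^J\big(z\eta t_j^2-Qt_j\big)-z\big(V(1)+2\big)\\
&\qquad\ge J\Big(r^{d+1}-\frac{Q^2}{4z\eta}\Big)-Q-z\big(V(1)+2\big).
\end{align*}
Choose $r$ close to $\phi$, then $z$ large, then $J$ large, and finally $M$ large. The minimum of~\eqref{eq:costlagr} then exceeds $(\phi^{d+1}-\epsilon)J$, and Lemma~\ref{lem:blueprint} completes the proof. The profile in which everyone plays the default action costs $Jr^{d+1}+2$, so $\opt=O(c)$. \qed

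\subsection{Proof of Theorem~\ref{thm:affine}}

Let $\tau=(2\sqrt7-5)/6\approx0.0486$ and $\beta=\frac12+\tau$. Then $\alpha^\star=2+\tau$ and $\beta^2=4\tau(\frac32+\tau)$.

\begin{lemma}
\label{lem:affine}
Every mixed profile $\vx$ satisfies
\[
\cost(\vx)\le\alpha^\star\opt+\beta\sum_i\reg_i(\vx)+\Phi(\vx)-\min\hat\Phi.
\]
\end{lemma}

\begin{proof}
Let $\va^\star$ be optimal. It suffices to prove, for every pure profile $\va$, that
\begin{equation}
\label{eq:aff}
\cost(\va)+\beta\Big(\sum_ic_i(a_i^\star,\va_{-i})-\cost(\va)\Big)+\hat\Phi(\va^\star)-\Phi(\va)\le\alpha^\star\cost(\va^\star),
\end{equation}
and then take expectations. We argue resource by resource. Let $N$ and $m$ be the loads under $\va$ and $\va^\star$. Each of the $m$ deviating players faces load at most $N+1$.

For the constant part of the latency, \eqref{eq:aff} reads $N+(\beta+1)(m-N)\le\alpha^\star m$. This holds because $\beta+1\le\alpha^\star$. For the linear part, we need
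\[
N^2+\beta\big(m(N+1)-N^2\big)+\frac{m^2}{2}+m-\frac{N^2+N}{2}\le(2+\tau)m^2,
\]
which rearranges to
\[
\big(\beta m-\tfrac12\big)N-\tau N^2\le\big(\tfrac32+\tau\big)\,m(m-1).
\]
For $m=0$ this is clear. For $m=1$ the left-hand side is $\tau N(1-N)\le0$, as $N$ is an integer. For $m\ge2$ the left-hand side is at most
\[
\frac{(\beta m-\frac12)^2}{4\tau}=\big(\tfrac32+\tau\big)\Big(m-\frac1{2\beta}\Big)^2.
\]
Since $\frac34\le\frac1{2\beta}\le1$, the square is at most $(m-\frac34)^2\le m(m-1)$.
\end{proof}

\paragraph{Item~\ref{item:dyn}} The first phase is projected gradient descent on the convex function $\hat\Phi$. After $\lceil\sqrt T\rceil$ steps, $\Phi\le\hat\Phi\le\min\hat\Phi+O(1/\sqrt T)$. These steps contribute $O(1/\sqrt T)$ to both averages.

The cost vector of player $i$ differs from $\nabla_i\Phi$ by a multiple of the all-ones vector, so the second phase is projected gradient descent on $\Phi$. Thus
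\[
\Phi(\vx^{(t+1)})\le\Phi(\vx^{(t)})-\frac L2\|\vx^{(t+1)}-\vx^{(t)}\|_2^2.
\]
In particular, $\Phi$ does not increase, and the squared step lengths have sum $O(1)$. The optimality condition of the projection and the Lipschitz bound give $\reg_i(\vx^{(t+1)})\le2\sqrt2L\|\vx^{(t+1)}-\vx^{(t)}\|_2$. By Cauchy--Schwarz, these quantities sum to $O(\sqrt T)$. Lemma~\ref{lem:affine} gives the bound on the cost. The cumulative regret of player $i$ is at most $\sum_t\reg_i(\vx^{(t)})$.

\paragraph{Item~\ref{item:pure}} Minimize $\hat\Phi$ by convex quadratic programming~\cite{KTK80}. Round the minimizer by the method of conditional expectations. This gives a pure profile of potential $\Phi_0\le\min\hat\Phi\le\frac32\opt$.

While some player can lower her cost by more than $2\epsilon\Phi_0/(3n)$, let her move. Each move lowers $\Phi\ge0$ by the same amount as her cost, so there are at most $3n/(2\epsilon)$ moves. At the end, the total regret is at most $\frac23\epsilon\Phi_0\le\epsilon\,\opt$. Lemma~\ref{lem:affine} gives the bound on the cost, since $\beta\le1$.

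\paragraph{Item~\ref{item:affhard}} We use the conventions of Appendix~\ref{app:weighted}, with a single type. Fix a rational $r>2$, a rational $\eta\in(0,1)$, and a large integer $M$ with $rM$ integral. Put $a=(r-1)/2$ and $b=(r-1)(r-\frac12)$. There are three configurations, each with $M$ planted slots.

\begin{center}
\begin{tabular}{ccccc}
\toprule
Weight & Latency & Planted users under $\vnu$ & Default slots & Limit of $R(t)$\\
\midrule
$a+\eta$ & $u$ & one, uniformly at random & $0$ & $1+t$\\
$b$ & $u$ & one, uniformly at random & $1$ & $2-(1+t)$\\
$1$ & $u/M^2$ & all $M$ & $rM$ & $(1-r)\big(t+r(1-t)\big)$\\
\bottomrule
\end{tabular}
\end{center}

Here $R(t)=\sum_j\big(c_j(\vnu_j,\vp_{-j})-c_j(\vw_j,\vp_{-j})\big)$, and the limits as $M\to\infty$ are uniform in $t$. In the first two rows, the other planted slots contribute an expected load tending to $t$. In the second row, the default slot contributes $1-t$. In the third row, the expected load is $M(t+r(1-t))$.

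Since $a+b=r(r-1)$ and $2a=r-1$, the weighted sum of the last column is exactly $\eta(1+t)$. The weighted social cost converges uniformly to a quadratic polynomial $C(t)$ with $C(0)=b+r^2$. So~\eqref{eq:costlagr} converges uniformly to $C(t)+z\eta\,t(1+t)$. This is at least $b+r^2$ on $[0,1]$ once $z\eta\ge\max_{[0,1]}|C'|$.

The planted cost is $c=a+\eta+b+1=r^2-r+1+\eta$. The blueprint is stable. Deviating to $\vw$ costs at least $2b+r\ge c$ in total, and a fresh draw from a marginal does not help, as before. The all-default profile costs $b+r^2=O(c)$. As $\eta\to0$ and $M\to\infty$, the gap tends to
\[
\frac{b+r^2}{r^2-r+1}=2+\frac{r-3}{2(r^2-r+1)}.
\]
As $r\to3+\sqrt7$, this tends to $2+\frac1{4\sqrt7+10}=\alpha^\star$. Lemma~\ref{lem:blueprint} completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:ppad}}

Rubinstein~\cite{Rub18} proved that, for some constant $\epsilon_0>0$, it is $\PPAD$-hard to find an $\epsilon_0$-Nash equilibrium of a polymatrix game of degree $3$ with two actions per player and utilities in $[0,1]$. Take such a game with $N$ players, and identify its mixed profiles with points $\vx\in[0,1]^N$.

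Let $h_i(\vx)\in[-1,1]$ be the advantage of action $1$ over action $0$ for player $i$. It is an affine function of the strategies of at most three neighbors, and it is $2$-Lipschitz in the $\ell_\infty$ norm. The best-response gap of $i$ is
\[
R_i(\vx)=(1-x_i)\max\{h_i(\vx),0\}+x_i\max\{-h_i(\vx),0\},
\]
which is $3$-Lipschitz. Let $S_i$ consist of $i$ and her neighbors.

\paragraph{The game} Put $\Lambda=2/\epsilon_0$, $k=\lceil16/\epsilon_0\rceil$, $K=4N/\epsilon$ and $I=\{0,\frac1k,\dots,1\}$.
\begin{itemize}
\item \emph{Proposer} $i$ chooses $a_i\in I$ and receives $a_i(1+2\Lambda h_i(\va))-a_i^2$. This is the quadratic-loss gadget attributed to Shmaya in~\cite{Rub18}.
\item \emph{Checker} $i$ either abstains and receives $0$, or submits a \emph{view} $\bm v\in I^{S_i}$ with $R_i(\bm v)\le\epsilon_0/2$. For a view she receives $1$, minus $K$ for each of her \emph{errors}. She makes one error for each $j\in S_i$ with $|a_j-v_j|>1/k$. She makes one more if $i>1$ and checker $i-1$ abstains.
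\end{itemize}
These utilities are sums of pairwise terms. Shift each term to make it nonnegative, and multiply all of them by a factor $\zeta=1/\mathrm{poly}(N)$ so that their total is always at most $\epsilon/4$. Add one player with a single action, who receives $1$ if checker $N$ submits a view and $0$ otherwise.

The game has bounded degree and constantly many actions per player, and $\opt\le1+\epsilon/4$. Let $\eta'=1/(20Kk^3)$ and $\eta=\zeta\eta'$. We argue with the unscaled utilities, for which the equilibrium error is $\eta'$.

\paragraph{All Nash equilibria are efficient} Fix an $\eta$-Nash equilibrium, and let $\bar\vx=\E\va$. Up to a constant, proposer $i$ expects $-(a-s_i)^2$ from action $a$, where $s_i=\frac12+\Lambda h_i(\bar\vx)$. Let $t_i$ be the point of $[0,1]$ nearest to $s_i$, and let $\hat t_i\in I$ be nearest to $t_i$.

An action with $|a-t_i|>1/k$ is worse than $\hat t_i$ by at least $3/(4k^2)$. Every other action is within $1/k$ of $\hat t_i$, since both lie in $I$. Hence
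\[
\Pr\big[|a_i-\hat t_i|>1/k\big]\le2k^2\eta',\qquad|\bar x_i-\hat t_i|\le2/k.
\]
If $|h_i(\bar\vx)|\ge1/(2\Lambda)$, then $\hat t_i$ is an exact best response to $\bar\vx_{-i}$. So in all cases $R_i(\hat t_i,\bar\vx_{-i})\le1/(2\Lambda)$, and $R_i(\hat{\bm t})\le1/(2\Lambda)+4/k\le\epsilon_0/2$. The restriction of $\hat{\bm t}$ to $S_i$ is therefore an admissible view.

We show by induction that each checker abstains with probability at most $2\eta'$. Given this for checker $i-1$ (or if $i=1$), the above view earns checker $i$ at least $1-K(8k^2\eta'+2\eta')\ge\frac12$. Abstaining loses at least $\frac12$, so it has probability at most $2\eta'$. The welfare is thus at least $1-2\eta'\ge1-\epsilon/2\ge(1-\epsilon)\opt$. In particular, $\opt\ge1$.

\paragraph{Any good CCE reveals a solution} Let $\vsig$ be an $\eta$-CCE with welfare at least $\epsilon\cdot\opt\ge\epsilon$. Then checker $N$ submits a view with probability at least $3\epsilon/4$. Each checker can deviate to abstaining, so her expected number of errors is at most $(1+\eta')/K\le2/K$. Consider
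\[
Y=\mathbf 1\{\text{checker $N$ submits a view}\}-(\text{total number of errors}).
\]
We have $\E_{\vsig}Y\ge3\epsilon/4-2N/K>0$. So $\E Y>0$ under one of the product distributions in $\vsig$. Since $Y$ is a sum of pairwise terms, the method of conditional expectations finds a pure profile with $Y>0$ in polynomial time.

In that profile, checker $N$ submits a view and nobody errs. Hence every checker submits a view within $1/k$ of the proposals $\va$. It follows that $R_i(\va)\le\epsilon_0/2+3/k\le\epsilon_0$ for all $i$. That is, $\va$ is an $\epsilon_0$-Nash equilibrium of the original game. \qed

\end{document}
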